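\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\newcommand{\CC}{\mathbb{C}}\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bY}{\mathbf{Y}}\newcommand{\bpi}{\boldsymbol{\pi}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Av}{Av}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
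\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{An asymptotic ring for complex reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Lusztig's asymptotic ring $J$ and Lusztig's homomorphism to all cyclotomic Hecke algebras of complex reflection groups. The homomorphism is invertible over the Rouquier ring, so the families of characters are the blocks of $J$. We deduce a cell structure away from the bad primes and a triangular factorisation of the decomposition matrices in every characteristic.
\end{abstract}

\maketitle

\section{Introduction}

For a Weyl group $W$, Lusztig \cite{Lu1} extracted from the Kazhdan--Lusztig basis a ring $J$, free of rank $|W|$ over $\ZZ$, and a homomorphism from the Iwahori--Hecke algebra to $\ZZ[v,v^{-1}]\otimes J$. This \emph{asymptotic ring} does not involve the parameter $v$, yet it governs all specialisations of the Hecke algebra. It gives the triangular shape of decomposition matrices \cite{GR} and cellular bases \cite{Ge1}. Rouquier \cite{Ro} used it to show that Lusztig's families of characters are the blocks of the Hecke algebra over a certain localisation $\cO$ of the ring of Laurent polynomials.

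For complex reflection groups, this last result was taken as the definition of families. They were determined case by case by Brou\'e--Kim \cite{BK}, Malle--Rouquier \cite{MR} and Chlouveraki \cite{Ch1}. Malle and Rouquier also computed decomposition matrices at the bad primes of $\cO$, and found properties of families for which they had no direct proof. The ring $J$ that explains the real case has been missing. For Coxeter groups with unequal parameters its construction rests on Lusztig's properties P1--P15 (see \cite{Lu2,Ge2}). For general $W$, the closest results known to us are over $\CC$: category $\cO$ gives local cell filtrations and basic sets (Ginzburg--Guay--Opdam--Rouquier \cite{GGOR}, Chlouveraki--Gordon--Griffeth \cite{CGG}). Integral cellular bases for all charges are known for $G(d,1,n)$ by Bowman \cite{Bo}.

In the first part of this article we construct $J$ for every complex reflection group and every cyclotomic choice of parameters (Theorem~\ref{main}). It is a canonical order in the group algebra of $W$. After a finite extension of scalars there is a homomorphism from the Hecke algebra $\cH$ to the Laurent polynomials over $J$, and it becomes an isomorphism over $\cO$. Moreover $\cH$ is filtered by ideals whose quotients come from projective $J$-modules.

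In the second part we draw the consequences. The families and the matrices of \cite{MR} are the blocks and the decomposition matrices of $J$. The ring $J$ is symmetric, and its Schur elements are the numbers $f_\chi$ of \cite{MR}. Once these are inverted, $\cH$ has a standard basis in the sense of Du--Rui \cite{DR}. Every decomposition matrix of $\cH$, in any characteristic, is a decomposition matrix of $J$ multiplied by a matrix of unitriangular shape. We also obtain a uniform proof that the invariants $a$ and $A$ are constant on families.

The proof uses the eigenvalue problem for Dunkl operators, studied by Opdam \cite{Op} and Dunkl--Opdam \cite{DO}. The idea that periodic monodromy yields a shift operator is taken from that theory; see also Berest--Chalykh \cite{BC} and Etingof--Varchenko \cite{EV}. We apply Birkhoff's theory \cite{Bi} to the resulting difference equation, and obtain integrality from the maximum principle. A link between asymptotics of Stokes data and canonical bases was proposed for quantum groups by Xu \cite{Xu}. The eigenvalues that we follow are those of Gaudin type operators, as in the Calogero--Moser cells of Bonnaf\'e--Rouquier \cite{BR}.

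Our arguments do not use the classification, but they rely on the freeness and splitting theorems recalled below, whose proofs do. From \S\ref{ss:sym} on we also use the symmetrising trace of Chavli--Chlouveraki--Pfeiffer--Psaromiligkos \cite{CCPP}. We make no claim about positive bases of $J$ or about anti-involutions, and our filtration is ordered by $a+A$ rather than by $a$.

\section{Hecke algebras and the asymptotic ring}

\subsection{Hecke algebras}

\subsubsection{}
Let $W$ be a finite reflection group on a complex vector space $V$, and let $X$ be the complement of its reflecting hyperplanes. For such a hyperplane $H$, let $\alpha_H$ be a linear form with kernel $H$ and let $d_H$ be the order of the pointwise stabiliser $W_H$. Let $s_H\in W_H$ be the element of determinant $\zeta_H=\exp(2\pi\ii/d_H)$.

The braid group $B_W$ is the group of deck transformations of the universal cover $\tilde X\to X/W$. We write $\beta\mapsto\bar\beta$ for the map $B_W\to W$, and $\sigma_H$ for a generator of the monodromy around $H$ lifting $s_H$. The universal cover $\tilde\CC^\times$ of $\CC^\times$ acts on $\tilde X$, and the full turn is a central element $\bpi$ of $B_W$.

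Let $k\subset\CC$ be a number field containing the $|W|$-th roots of unity, $R$ its ring of integers and $A=R[v,v^{-1}]$. Fix integers $m_{H,j}$, for $0\le j<d_H$, that depend only on $j$ and on the orbit of $H$. The \emph{cyclotomic Hecke algebra} $\cH$ is the quotient of $A[B_W]$ by the relations
\[ \prod_{j}(\sigma_H-\zeta_H^jv^{m_{H,j}})=0 \]
(see \cite{BMR}). The algebra of \cite{MR} is the case where $m_{H,0}>0$ is independent of $H$ and the other $m_{H,j}$ vanish. We have $\cH/(v-1)\cH=RW$. By the freeness theorem, $\cH$ is a free $A$-module of rank $|W|$; see \cite[\S2.2]{CCPP} for references.

By \emph{enlarging $A$} we mean replacing $k$ by a finite extension and $v$ by a root of $v$. After enlarging $A$, the algebra $k(v)\cH$ is split semisimple \cite[Thm.~5.2]{Ma}, and $v\mapsto1$ identifies its irreducible characters with $\Irr(W)$. We assume this from now on.

\subsubsection{}
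Let $\epsilon_{H,j}$ be the idempotent of $kW_H$ on which $s_H$ acts by $\zeta_H^j$, and put
\[ C_H=-d_H\sum_jm_{H,j}\epsilon_{H,j},\qquad C=\sum_HC_H .\]
The element $C$ is central in $RW$ and acts on $\chi\in\Irr(W)$ by an integer $n_\chi$. On the corresponding representation of $k(v)\cH$, the element $\bpi$ acts by $v^{-n_\chi}$ (Brou\'e--Michel \cite{BM}). Up to an additive constant, $n_\chi$ is the invariant $a(\chi)+A(\chi)$; see \cite[\S3]{CGG}.

Let $\cO$ be the localisation of $A$ at $1+v\ZZ[v]$. It is a subring of $R((v))$. The \emph{families} are the blocks of $\cO\cH$ \cite[Def.~2.4]{MR}.

\subsection{The asymptotic ring}

Let $n$ be one of the integers $n_\chi$. The central idempotent of $k(v)\cH$ attached to the characters with $n_\chi=n$ is
\[ e_n=\prod_{n'\ne n}\frac{\bpi-v^{-n'}}{v^{-n}-v^{-n'}}\in\cO\cH, \]
where $n'$ runs over the other values. For the remaining integers $n$ we put $e_n=0$. Define
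\begin{gather*}
\cI_n=\{h\in\cH\mid e_{n'}h=0\text{ for all }n'<n\},\qquad \cM_n=e_n\cI_n\cong\cI_n/\cI_{n+1},\\
\cJ_n=\{a\in e_nk(v)\cH\mid a\cM_n\subset\cM_n\},\qquad \cJ=\prod_n\cJ_n .
\end{gather*}
The ideals $\cI_n$ are those considered over $\CC$ in \cite[\S4]{CGG}. We have $\cH\subset\cJ$, and $\cM_n$ is a left ideal of $\cJ_n$. Enlarging $A$ is a flat base change, so it commutes with these constructions, up to a rescaling of the index $n$.

\begin{defn}
The \emph{asymptotic ring} of $\cH$ is the $R$-algebra $J=\cJ/(v-1)\cJ$. It is the product of the algebras $J_n=\cJ_n/(v-1)\cJ_n$.
\end{defn}

\begin{thm}\label{main}
After enlarging $A$, the following hold.
\begin{itemize}
\item[(a)] There are isomorphisms of $A$-algebras $\cJ_n\cong A\otimes_RJ_n$ that are the identity modulo $v-1$. We write $\phi:\cH\to A\otimes_RJ$ for the resulting homomorphism.
\item[(b)] The $\cJ_n$-module $\cM_n$ is isomorphic to $A\otimes_RM_n$, where $M_n$ is a $J_n$-module that is free over $R$ and locally free of rank one over $J_n$.
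\item[(c)] The map $\phi$ induces an isomorphism $\cO\cH\cong\cO\otimes_RJ$.
\item[(d)] At $v=1$, the map $\phi$ identifies $J$ with an $R$-order of $kW$ containing $RW$.
\end{itemize}
\end{thm}

The theorem follows from the next statement, whose proof occupies \S\S\ref{s:system}--\ref{s:limit}.

\begin{prop}\label{core}
After enlarging $A$, there is an $A$-basis of $\cH$ with two properties. Each $\cI_n$ is spanned by a part of it. In the induced basis of $\cM_n$, the algebra $e_nk(v)\cH$, acting on the left, is spanned over $k(v)$ by matrices with entries in $k$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $M_n$ be the $R$-span of the basis of $\cM_n$. The matrices in $e_nk(v)\cH$ with entries in $R$ form a subalgebra $J'_n$ of $\End_R(M_n)$. It is a direct summand as an $R$-module, and it spans $e_nk(v)\cH$. Hence $\cJ_n=A\otimes J'_n$ and $J'_n=J_n$. This gives (a).

As $e_n\in\cO\cH$, we have $\cO\cM_n=e_n\cO\cH$. This ring contains $e_n$, so it equals $\cO\cJ_n$. This gives (c).

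Let $F=R/\fp$ with $\fp$ maximal. Since $\cO$ maps to $F(v)$, we get $F(v)\otimes M_n\cong F(v)\otimes J_n$. By the Noether--Deuring theorem $FM_n\cong FJ_n$. Nakayama's lemma and equality of ranks give $R_\fp M_n\cong R_\fp J_n$, whence (b).

Finally, the kernel of $kW\to kJ$ acts by zero on the quotients of the filtration of $kW$ induced by the $\cI_n$. It is therefore nilpotent, hence zero. Comparing dimensions gives (d).
\end{proof}

\begin{exmp}
Let $W$ be cyclic, with parameters $\zeta^jv^{m_j}$. Then $J$ is the product, over the values $m$ of the $m_j$, of the rings $R[s]/\prod_{m_j=m}(s-\zeta^j)$, and $\phi(\sigma)=(v^ms)_m$.
\end{exmp}

\section{A differential system and a difference equation}\label{s:system}

\subsection{Method}
We realise $\cH$ as the space of solutions of a differential system with a parameter $\kappa$, where
\[ v=\exp(2\pi\ii\kappa). \]
Since $\kappa$ and $\kappa+1$ give the same $v$, the solutions also satisfy a difference equation in $\kappa$, which depends on an auxiliary point $y\in\CC^\times$. For general $y$, its asymptotics define a grading of $\cH_\CC=\CC\otimes_R\cH$. We check that this grading is integral for large $y$, and deduce from the maximum principle that it is always integral. For small $y$ it is compatible with the $\cI_n$ and the $\cJ_n$.

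After enlarging $A$, we may multiply the $\sigma_H$ in each orbit by a power of $v$ \cite[Prop.~2.16]{BMR}. This only shifts all the $n_\chi$ by a constant. So we assume until the end of \S\ref{s:limit} that $\sum_jm_{H,j}=0$ for all $H$.

We give $\CC W$ the Hermitian norm for which $W$ is orthonormal. Left multiplication by $C_H$, and hence by $C$, is then a Hermitian matrix \emph{with zero diagonal}. We write $\cH_\kappa$ for the specialisation of $\cH_\CC$ at $v=\exp(2\pi\ii\kappa)$.

\subsection{The system}

\subsubsection{}
Fix $\lambda\in V^*$ with trivial stabiliser. For $p\in V$, let $\Lambda(p)$ be the diagonal operator $w\mapsto\langle w\lambda,p\rangle w$ on $\CC W$. Consider the system
\begin{equation}\label{sys}
df=\Big(d\Lambda+\kappa\sum_HC_H\frac{d\alpha_H}{\alpha_H}\Big)f,\qquad f:\tilde X\to\CC W .
\end{equation}
Without the term $d\Lambda$ this is the Knizhnik--Zamolodchikov system, which is integrable \cite[\S4]{BMR}. For $s\in W_H$ we have $sw\lambda-w\lambda\in\CC\alpha_H$, so $[d\Lambda,C_H]\wedge d\alpha_H=0$. Hence \eqref{sys} is integrable too.

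The group $B_W$ acts on solutions by $(\beta f)(p)=\bar\beta f(\beta^{-1}p)$. The system has a simple pole along $H$ with residue $\kappa C_H$. For general $\kappa$, the element $\sigma_H$ therefore acts by a conjugate of $s_H\exp(-2\pi\ii\kappa C_H/d_H)$. By continuity, the solutions form an $\cH_\kappa$-module for every $\kappa$.

\subsubsection{}
Let $U_w$ be the set of $\xi\in V$ such that $\re\langle w\lambda,\xi\rangle<\re\langle w'\lambda,\xi\rangle$ for all $w'\ne w$. It is an open convex cone, and it is not empty because $W\lambda$ lies on a sphere. The cones $U_w=wU_1$ are disjoint, so they lie in $X$.

\begin{lem}\label{ray}
There is a unique solution $\psi_w$ on $U_w$ such that $e^{-\langle w\lambda,q\rangle}\psi_w(q)\to w$ as $q\to\infty$ along any half-line with direction in $U_w$. It is holomorphic in $\kappa$.

Let $\xi\in U_w$ and $p+\RR_{\ge0}\xi\subset X$, and continue $\psi_w$ backwards along $\rho p+\RR_{\ge0}\xi$. Then
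\[ \psi_w(\rho p)=e^{\rho\langle w\lambda,p\rangle+O(|\kappa|^2/\rho)}\big(w+O(|\kappa|/\rho)\big)\qquad\text{for }\rho\ge\rho_0(1+|\kappa|), \]
where $\rho_0$ and the implied constants are locally uniform in $p$.
\end{lem}

\begin{proof}
On the half-line $q=\rho(p+t\xi)$, put $g(t)=e^{-\langle w\lambda,q\rangle}f(q)$. Then $g'=(\rho D+\kappa N(t))g$. Here $D$ is diagonal, its entry at $w$ is $0$, and its other entries have real part at least some $c>0$. The matrix $N(t)$ is $O(1/(1+t))$ and has zero diagonal.

Write $g=\gamma\cdot(w+\eta)$ with $\eta\perp w$. The equation becomes
\[ \eta'=\rho D\eta+\kappa Q(t,\eta),\qquad \gamma'=\kappa(N\eta)_w\gamma, \]
where $Q=(N(w+\eta))^\perp-(N\eta)_w\eta$. For $|\eta|\le1$, both $Q$ and its Lipschitz constant are $O(1/(1+t))$. For $\rho\ge\rho_0(1+|\kappa|)$, the equation
\[ \eta(t)=-\kappa\int_t^\infty e^{\rho(t-s)D}Q(s,\eta(s))\,ds \]
is thus solved by contraction. The solution is holomorphic in $\kappa$ and satisfies $\eta=O(|\kappa|/(\rho(1+t)))$. Take $\gamma(t)=\exp(-\kappa\int_t^\infty(N\eta)_w)$. This gives a solution with $g\to w$ that satisfies the stated estimate.

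Since $N_{ww}=0$, any solution satisfies, for fixed $\kappa$ and $\rho$,
\[ (|g|^2)'\ge2\rho c|g^\perp|^2-c'(1+t)^{-1}|g^\perp||g|\ge-c''(1+t)^{-2}|g|^2 .\]
So a non-zero $g$ cannot tend to $0$. This gives uniqueness on each half-line.

These half-lines eventually lie in $U_w$, so each gives a solution on $U_w$. Parallel half-lines give the same solution, because transport from $q$ to $q+p'$ tends to $e^{\Lambda(p')}$ as $q\to\infty$ in the direction $\xi$. Finally, the estimate with $p=\xi'\in U_w$ shows that the solution for the direction $\xi$ has the property that defines the solution for $\xi'$.
\end{proof}

\subsubsection{}
Fix a lift of $U_1$ to $\tilde X$ and extend $\psi_1$ from it to a solution $\psi$. By equivariance, the extension of $\psi_w$ from any lift of $U_w$ is $\beta\psi$ for a braid $\beta$ with $\bar\beta=w$.

Fix $x\in\tilde X$ such that the numbers $\lambda_w=\langle w\lambda,x\rangle$ are distinct, and write $\Lambda=\Lambda(x)$. For $z\in\tilde\CC^\times$ define
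\[ Y_\kappa(z):\cH_\kappa\to\CC W,\qquad h\mapsto(h\psi)(zx). \]
This map is holomorphic in $\kappa$ and $z$, and
\begin{equation}\label{ode}
z\partial_zY_\kappa=(z\Lambda+\kappa C)Y_\kappa,\qquad Y_\kappa(e^{2\pi\ii}z)=Y_\kappa(z)\bpi^{-1}.
\end{equation}

We say that an $A$-basis $(b_w)_{w\in W}$ of $\cH$ is \emph{adapted} to a compact interval $I\subset\RR$ if, for some $\rho_0$,
\[ Y_\kappa(z)b_w=e^{z\lambda_w+O((1+|\kappa|)^2/|z|)}\big(w+O((1+|\kappa|)/|z|)\big) \]
whenever $\arg z\in I$ and $|z|\ge\rho_0(1+|\kappa|)$. Write $w'\prec_Iw$ if $\re e^{\ii\alpha}(\lambda_{w'}-\lambda_w)<0$ for all $\alpha\in I$. Let $N_I$ be the group of matrices $u$ over $A$ with diagonal $1$ whose other non-zero entries $u_{w'w}$ satisfy $w'\prec_Iw$.

Put
\[ L(y)=y\Lambda+C. \]
For large $y$, its eigenvalues are $\mu_w(y)=y\lambda_w+O(1/y)$, and it is diagonalised by a matrix $P(y)=1+O(1/y)$ that is holomorphic in $1/y$. Let $S_w(y)=y\lambda_w+O(1/y)$ be the solution of $yS_w'=\mu_w$.

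\begin{prop}\label{adapted}
\begin{itemize}
\item[(a)] The map $Y_\kappa(z)$ is invertible. Every compact interval of length less than $\pi$ admits an adapted basis.
\item[(b)] Two bases adapted to $\{\alpha\}$ differ by an element of $N_{\{\alpha\}}$.
\item[(c)] If $(b_w)$ is adapted to $I$, then
\[ Y_\kappa(\kappa y)b_w=e^{\kappa S_w(y)}(w+O(1/y)) \]
uniformly for $|\kappa|\ge1$, $\arg(\kappa y)\in I$ and $|y|$ large.
\end{itemize}
\end{prop}

\begin{proof}
Fix $\alpha$. Choose $\xi_w\in U_w$ such that the half-line from $e^{\ii\alpha}x$ with direction $\xi_w$ avoids the hyperplanes. Lemma~\ref{ray} gives braids $b_w$ lifting $w$ that satisfy the required estimate on a neighbourhood of $\alpha$. So $Y_\kappa(z)$ is surjective. By freeness it is bijective, and $(b_w)$ is a basis of every $\cH_\kappa$. The determinant of $(b_w)$ in an $A$-basis of $\cH$ has no zero on $\CC^\times$, so it is a monomial. Its value at $v=1$ is a unit of $R$, because $W$ is a basis of $RW$. Thus $(b_w)$ is an $A$-basis, adapted to a neighbourhood of $\alpha$.

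If $b$ and $bu$ are adapted to $\{\alpha\}$, then for each $\kappa$ we have $e^{z\Lambda}ue^{-z\Lambda}\to1$ along $\arg z=\alpha$. This gives (b). Conversely, if $b$ is adapted to $I$ and $u\in N_I$, then $bu$ is adapted to $I$. Indeed the additional terms have relative size $O(e^{c|\kappa|-c'|z|})$ with $c'>0$, which is $O(1/|z|)$ once $\rho_0$ is large.

Now let $b$ and $b'=bu$ be adapted to $I=[\alpha_0,\alpha]$ and $I'=[\alpha,\alpha_1]$, where $\alpha_1-\alpha_0<\pi$. Each inequality $\re e^{\ii\theta}(\lambda_{w'}-\lambda_w)<0$ holds on open intervals of length $\pi$. So $w'\prec_{\{\alpha\}}w$ implies $w'\prec_Iw$ or $w'\prec_{I'}w$. The group $N_{\{\alpha\}}$ is the product of its root subgroups taken in any order. Hence $u=u_1u_2$ with $u_1\in N_I$ and $u_2\in N_{I'}$, and $bu_1=b'u_2^{-1}$ is adapted to $I\cup I'$. Now (a) follows by compactness.

For (c), the vector $g=P(y)^{-1}Y_\kappa(\kappa y)b_w$ satisfies $y\partial_yg=(\kappa\diag(\mu)+O(1/y))g$ and $g=g_w\cdot(w+O(1/y))$. Therefore $y\partial_y\log(g_we^{-\kappa S_w})=O(1/y)$. For fixed $\kappa$, the function $g_we^{-\kappa S_w}$ tends to $1$ as $y\to\infty$ along a ray. Integrating along that ray gives (c).
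\end{proof}

\subsection{The shift of the parameter}

Let $\Delta$ be the discrete set of those $\kappa$ for which $\kappa(n_\chi-n_{\chi'})\in\ZZ$ for some $n_\chi\ne n_{\chi'}$. For $\kappa\notin\Delta$, the Frobenius method gives
\begin{equation}\label{frob}
Y_\kappa(z)=F_\kappa(z)z^{\kappa C}\ell_\kappa,
\end{equation}
where $\ell_\kappa:\cH_\kappa\to\CC W$ is an isomorphism and $F_\kappa=\sum_{j\ge0}F_jz^j$ is entire and invertible. The coefficients are given by $F_0=1$ and $(j-\kappa\ad C)F_j=\Lambda F_{j-1}$. By \eqref{ode} we have $\ell_\kappa\bpi\ell_\kappa^{-1}=v^{-C}$. Hence $\ell_\kappa e_n=\epsilon_n\ell_\kappa$, where $\epsilon_n$ is the projector of $\CC W$ on the $n$-eigenspace of $C$.

For $\re\kappa\ge0$, $\kappa\ne0$ and $y\in\tilde\CC^\times$, put $\bY(\kappa,y)=Y_\kappa(\kappa y)$, taking $|\arg\kappa|\le\pi/2$. Then
\begin{equation}\label{yode}
y\partial_y\bY=\kappa L(y)\bY .
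\end{equation}
Since $\cH_{\kappa+1}=\cH_\kappa$, we can form $T(\kappa,y)=\bY(\kappa+1,y)\bY(\kappa,y)^{-1}$.

\begin{prop}\label{shift}
The matrix $T$ extends to a holomorphic function of $y\in\CC^\times$ and $|\kappa|>1$, including $\kappa=\infty$. The matrix $T_0(y)=T(\infty,y)$ is invertible and commutes with $L(y)$. Where $L(y)$ has simple spectrum, $T_0(y)$ acts on the eigenline of an eigenvalue $\mu(y)$ by $e^{S(y)}$, with $yS'=\mu$.
\end{prop}

\begin{proof}
The matrix $G(\kappa,z)=Y_{\kappa+1}(z)Y_\kappa(z)^{-1}$ is single-valued in $z$ by \eqref{ode}. Adapted bases show that it tends to $1$ as $z\to\infty$. For $\kappa\notin\Delta$, the matrix $\ell_{\kappa+1}\ell_\kappa^{-1}$ commutes with $C$, so
\[ G=F_{\kappa+1}\,z^C\ell_{\kappa+1}\ell_\kappa^{-1}F_\kappa^{-1} \]
has a pole of order at most $\max|n_\chi|$ at $z=0$. By continuity, $G=\sum_{j\ge0}G_j(\kappa)z^{-j}$ for all $\kappa$, with $G_0=1$ and finitely many terms. From \eqref{ode} we get
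\[ -jG_j=[\Lambda,G_{j+1}]+\kappa[C,G_j]+CG_j .\]
The off-diagonal part of this equation gives the off-diagonal part of $G_{j+1}$ in terms of $G_j$. As $C$ has zero diagonal, for $j\ge1$ the diagonal part gives the diagonal of $G_j$ in terms of its off-diagonal part. So each $G_j$ is a polynomial in $\kappa$.

Thus $G(\kappa,\kappa y)$ is a Laurent polynomial in $\kappa$ and a polynomial in $1/y$, equal to $1$ at $y=\infty$. Let $\kappa^dG^*(y)$ be its term of highest degree in $\kappa$. Then $d\ge0$, and $G^*(\infty)=0$ if $d>0$.

We have $T=U\cdot G(\kappa,\kappa y)$, where $U$ is the transport from $s=0$ to $s=1$ for the equation $df/ds=(y\Lambda+\frac{\kappa+1}{\kappa+s}C)f$. The matrix $U$ is holomorphic for $|\kappa|>1$ and equals $e^{L(y)}$ at $\kappa=\infty$. So $T=\kappa^d(T_0+T_1/\kappa+\cdots)$ with $T_0=e^LG^*$. By \eqref{yode} we have $y\partial_yT=(\kappa+1)LT-\kappa TL$, whence
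\[ [L,T_0]=0,\qquad yT_0'=[L,T_1]+LT_0 .\]
Suppose $L$ has simple spectrum, and let $\Pi$ be the projector for an eigenvalue $\mu$. The matrix $\Pi'$ has zero diagonal in an eigenbasis of $L$. Hence $\beta=\tr(\Pi T_0)$ satisfies $y\beta'=\mu\beta$.

For large $y$, the eigenvalues of $T_0$ are therefore $c_we^{S_w}$ with constants $c_w$. Those of $G^*$ are $c_we^{S_w-\mu_w}$, and they tend to $c_w$. If $d>0$, all $c_w$ vanish, so $G^*=0$, which is absurd. Hence $d=0$ and all $c_w=1$. It follows that $\det T_0=e^{y\tr\Lambda}$.
\end{proof}

\section{Gradings of the Hecke algebra}

\subsection{Birkhoff's solutions}

The following lemma is classical \cite{Bi}. We include a proof of the form we need.

\begin{lem}\label{birk}
Let $T(\kappa)$ be a matrix that is holomorphic at $\kappa=\infty$. Suppose that $T(\infty)$ has a basis of eigenvectors $u_j$ with eigenvalues $e^{S_j}$, the $\im S_j$ being distinct modulo $2\pi$. Then the equation $f(\kappa+1)=T(\kappa)f(\kappa)$ has solutions $f_j$, holomorphic in some right half-plane, such that
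\[ f_j(\kappa)=e^{\kappa S_j}\kappa^{\gamma_j}(u_j+o(1)) \]
as $|\kappa|\to\infty$ in that half-plane, for suitable $\gamma_j\in\CC$.
\end{lem}

\begin{proof}
Work in the basis $(u_l)$. A change of unknown by a matrix $1+T'/\kappa$, with $T'$ constant, reduces us to the case $T=\diag(e^{S_l}(1+\gamma_l/\kappa))+O(\kappa^{-2})$. Substituting $f=e^{\kappa S_j}\kappa^{\gamma_j}(u_j+g)$ gives
\[ g(\kappa+1)-Eg(\kappa)=K(\kappa)(u_j+g(\kappa)),\qquad E=\diag(e^{S_l-S_j}). \]
Here $K$ is holomorphic and zero at $\infty$, and its row $j$ is $O(\kappa^{-2})$. So $K$ is the Laplace transform of a function $\hat K(t)=O(e^{r_0t})$ on $t\ge0$, whose row $j$ is $O(te^{r_0t})$.

We seek $g$ as the Laplace transform of a solution of
\[ (e^{-t}-E)\varphi=\hat Ku_j+\hat K*\varphi .\]
For $l\ne j$, the number $e^{S_l-S_j}$ is not in $\RR_{\ge0}$, so $|e^{-t}-e^{S_l-S_j}|$ is bounded below. Also $|e^{-t}-1|\ge\frac12\min(t,1)$. In the norm $\sup|\varphi(t)|e^{-rt}$, the operator $\varphi\mapsto(e^{-t}-E)^{-1}\hat K*\varphi$ therefore has norm $O(1/(r-r_0))$, and $(e^{-t}-E)^{-1}\hat Ku_j$ has finite norm. For large $r$ there is thus a solution. By the Riemann--Lebesgue lemma, $g\to0$ in $\re\kappa\ge r+1$.
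\end{proof}

\subsection{Exponents and walls}

Let $Z\subset\CC^\times$ be the finite set where $L(y)$ has a multiple eigenvalue. Near a point outside $Z$, we call \emph{exponents} the holomorphic functions $S$ of Proposition~\ref{shift}. They form $|W|$ orbits under translation by $2\pi\ii\ZZ$. The difference of two exponents in different orbits has a nowhere vanishing derivative.

Put $\delta_S=\im S/2\pi$. We say that $y$ is \emph{regular} if it lies outside $Z$ and the numbers $\delta_S(y)$ are distinct. We use the same words for points of $\tilde\CC^\times$.

For $0\ne h\in\cH_\CC$ and $y\in\tilde\CC^\times$, define three rates of growth:
\begin{gather*}
\deg_yh=\limsup_{v\to\infty}\frac{\log|\bY(\kappa,y)h|}{\log v},\qquad
\val_yh=\liminf_{v\to0}\frac{\log|\bY(\kappa,y)h|}{\log v},\\
r_y(h)=\limsup_{\kappa\to+\infty}\frac{\log|\bY(\kappa,y)h|}{\kappa}.
\end{gather*}
In the first two, $v$ is real and positive and $\kappa$ is purely imaginary, so that $|e^{\kappa S}|=v^{\delta_S}$. By \eqref{yode}, all three are locally Lipschitz in $y$, with constants independent of $h$.

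\begin{lem}\label{grading}
\begin{itemize}
\item[(a)] Let $y$ be regular. Then $\cH_\CC$ has a $\CC$-basis $(h_S(y))$, indexed by the exponents, such that $vh_S=h_{S+2\pi\ii}$ and
\[ \bY(\kappa,y)h_S=e^{\kappa S(y)}\kappa^{\gamma_S}(u_S+o(1))\qquad(\re\kappa\ge0,\ |\kappa|\to\infty), \]
where $u_S$ is an eigenvector of $L(y)$ for the eigenvalue $yS'(y)$. Moreover
\[ \deg_yh=\max\delta_S(y),\quad \val_yh=\min\delta_S(y),\quad r_y(h)=\max\re S(y), \]
where $S$ runs over the exponents such that $h_S$ occurs in $h$.
\item[(b)] Let $y_0$ lie outside $Z$, and let $y,y'$ be regular and close enough to $y_0$. If $h_{S'}(y)$ occurs in $h_S(y')$, then $\delta_{S'}(y_0)=\delta_S(y_0)$ and $\re S'(y_0)\le\re S(y_0)$. In particular, the lines $\CC h_S(y)$ are locally constant on the set of regular points.
\end{itemize}
\end{lem}

\begin{proof}
Choose one exponent in each orbit, and let $\Phi(\kappa)$ be the matrix of solutions given by Lemma~\ref{birk} for $T(\kappa,y)$. Fix an $A$-basis of $\cH$. The matrix $\bY(\kappa,y)^{-1}\Phi(\kappa)$ is holomorphic, has period $1$, and is invertible for large $\kappa$. It therefore defines an invertible holomorphic function of $v\in\CC^\times$.

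We have $\|\bY(\kappa,y)^{\pm1}\|\le e^{c|\kappa|}$ for $|\kappa|\ge1$. Indeed this holds for large $y$ by Proposition~\ref{adapted}, and then for every $y$ by \eqref{yode}. So our function and its inverse have polynomial growth at $v=0$ and $v=\infty$, and they are Laurent polynomials. Its columns form a basis of $\cH_\CC$ over $\CC[v,v^{-1}]$, and their multiples by powers of $v$ are the $h_S$.

The asymptotic formula extends to $\re\kappa\ge0$ by applying the difference equation a bounded number of times. The formulas for the rates follow, since the chosen $u_S$ are linearly independent. This proves (a).

By the Lipschitz property, $\deg_y$ and $\val_y$ of $h_S(y')$ are close to $\delta_S(y_0)$, and $r_y$ is close to $\re S(y_0)$. The numbers $\delta_{S'}(y_0)$ form a finite union of cosets of $\ZZ$, and the $\re S'(y_0)$ form a finite set. So (b) follows from (a).
\end{proof}

We also need to describe the exponents near a point $y_1\in Z\cup\{0\}$. There the eigenvalues of $L$ are holomorphic in some root $(y-y_1)^{1/e}$. So are the exponents, apart from a term $n\log y$ when $y_1=0$, where $n$ is an eigenvalue of $C$. Write $y-y_1=\rho^ee^{\ii\theta}$. Then the $\delta_S$ are real analytic in $(\rho,\theta)$ up to $\rho=0$. A relatively compact semianalytic set has finitely many connected components. Hence:
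\begin{equation}\label{finite}
\parbox{0.82\textwidth}{in a small disc around any point of $\CC$, cut along a radius, the regular points form finitely many connected components.}
\end{equation}

\subsection{Integrality}

Let $\bar\ZZ\subset\CC$ be the ring of all algebraic integers.

\begin{prop}\label{integral}
For regular $y$, the vectors $h_S(y)$ can be rescaled so as to form a $\bar\ZZ$-basis of $\bar\ZZ\otimes_R\cH$.
\end{prop}

\begin{proof}
Fix a non-archimedean absolute value on $\CC$, with valuation ring $\mathcal{R}$. Put $\cH^\circ=\mathcal{R}\otimes_R\cH$, and write $E^\circ=E\cap\cH^\circ$ for a subspace $E$ of $\cH_\CC$. The lattice $\cH^\circ$ defines a norm $\|\cdot\|$ on $\cH_\CC$ and on its exterior powers over $\CC$.

\smallskip
\emph{Step 1: a function that measures the failure of integrality.}
Let $y$ be regular, and let $t\in\RR$ be distinct from all $\delta_S(y)$. Let $\cH_{<t}$ and $\cH_{>t}$ be the spans of the $h_S$ with $\delta_S<t$ and with $\delta_S>t$. Their non-zero elements are characterised by $\deg_yh<t$ and by $\val_yh>t$.

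Fix an $A$-basis $(b_w)$, and let $Q$ be the span of the $v^ab_w$ with $|a|\le N$. For large $N$, the space $\cH_{>t}$ is the sum of $Q\cap\cH_{>t}$ and of the span of the $v^ab_w$ with $a>N$. The same holds for $\cH_{<t}$ with $a<-N$. So $Q\cap\cH_{<t}$ and $Q\cap\cH_{>t}$ are complementary in $Q$. Let $\omega$ and $\omega'$ generate their top exterior powers, and put
\[ \tau_t(y)=\log\frac{\|\omega\|\,\|\omega'\|}{\|\omega\wedge\omega'\|}\ge0 .\]
Then $e^{-\tau_t}$ is the absolute value of a generator of the Fitting ideal of the $\mathcal{R}$-module $\cH^\circ/(\cH^\circ_{<t}+\cH^\circ_{>t})$. So $\tau_t$ does not depend on the choices, and it vanishes exactly when $\cH^\circ=\cH^\circ_{<t}\oplus\cH^\circ_{>t}$.

Multiplication by $v$ and by $\bpi$ preserves $\cH^\circ$. Hence $\tau_{t+1}=\tau_t$, and by \eqref{ode} the number $\tau_t(y)$ depends only on the image of $y$ in $\CC^\times$. Put
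\[ \Psi(y)=\int_0^1\tau_t(y)\,dt\ge0 .\]
Near a regular point, the lines $\CC h_S$ and the order of the $\delta_S$ are constant. So $\Psi$ is there an affine combination of the $\delta_S$ with constant coefficients, and it is harmonic. On a connected set of regular points, $\tau_t$ takes finitely many values. By \eqref{finite}, $\Psi$ is bounded near each point of $\CC$.

\smallskip
\emph{Step 2: $\Psi$ vanishes for large $y$.}
Fix $\alpha$. Take bases $b^+$ and $b^-$ adapted to $[\alpha-2\pi/3,\alpha]$ and to $[\alpha,\alpha+2\pi/3]$. Let $y$ be regular and large, with $|\arg y-\alpha|\le\pi/6$, and put $\delta_w=\im S_w(y)/2\pi$. As $v\to\infty$ we have $\arg\kappa=-\pi/2$, and as $v\to0$ we have $\arg\kappa=\pi/2$. By Proposition~\ref{adapted}(c),
\[ \cH_{<t}=\langle v^ab_w^+\mid a+\delta_w<t\rangle_\CC,\qquad \cH_{>t}=\langle v^ab_w^-\mid a+\delta_w>t\rangle_\CC . \]
By Proposition~\ref{adapted}(b), the bases $b^+$ and $b^-$ differ by a unitriangular matrix over $A$. Filtering $\cH$ accordingly, we see that the two displayed families together form an $R$-basis of $\cH$. So $\tau_t(y)=0$. Finitely many values of $\alpha$ cover all directions in $\CC^\times$.

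\smallskip
\emph{Step 3: $\Psi$ is subharmonic across the walls.}
Let $\mathcal{E}$ consist of $0$, of $Z$, and of the non-regular points at which either two exponents take the same value or the non-regular locus is not a smooth arc. This set is closed and countable.

Let $y_0\notin\mathcal{E}$ be non-regular, and let $\Gamma$ be the non-regular arc through it. Group the exponents into clusters according to the value of $\delta_S(y_0)$. If $S\ne S'$ lie in one cluster, then $\delta_S-\delta_{S'}$ has a non-zero gradient, so it vanishes on $\Gamma$ and changes sign across it.

Consider a cluster $S_1,\dots,S_m$. Write $\delta_j=\delta_{S_j}$, and number so that $\delta_1<\dots<\delta_m$ on the first side of $\Gamma$. The order is reversed on the second side. Let $h_j$ and $h'_j$ be the basis vectors on the two sides. By Lemma~\ref{grading}(b) they span the same space, and the transition matrix is triangular for the order of the distinct numbers $\re S_j(y_0)$. After rescaling the $h'_j$, all its principal minors equal $1$.

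Let $\tau_0$ and $\tau_m$ be the values of $\tau_t$ just below and just above the cluster. They are the same on both sides. For $0<j<m$, let $\tau_j$ and $\tau'_j$ be the values on the two sides for $t$ between $\delta_j$ and $\delta_{j+1}$. We claim that
\begin{equation}\label{convex}
\tau_j+\tau'_j\ge\tau_0+\tau_m .
\end{equation}

Take one space $Q$ large enough for all these values of $t$. Let $\omega_-$ and $\omega_+$ generate the top exterior powers of the parts of $Q$ below and above the cluster. Put $p=h_1\wedge\dots\wedge h_j$ and $q=h_{j+1}\wedge\dots\wedge h_m$, and define $p',q'$ likewise. We omit the sign $\wedge$. The condition on minors gives $pq=pq'=p'q=p'q'$. With $\Omega=\|\omega_-pq\,\omega_+\|$, we have
\begin{align*}
\Omega^2e^{\tau_j+\tau'_j}&=\|\omega_-p\|\,\|\omega_-q'\|\cdot\|p'\omega_+\|\,\|q\,\omega_+\|,\\
\Omega^2e^{\tau_0+\tau_m}&=\|\omega_-\|\,\|\omega_-pq'\|\cdot\|\omega_+\|\,\|p'q\,\omega_+\| .
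\end{align*}
Decomposable vectors satisfy $\|a\|\|abc\|\le\|ab\|\|ac\|$, as one sees in the quotient by the subspace defined by $a$. Applying this with $a=\omega_-$ and with $a=\omega_+$ proves \eqref{convex}.

Let $\Psi^+$ and $\Psi^-$ be the harmonic functions near $y_0$ that agree with $\Psi$ on the first and on the second side. Their difference is the sum, over the clusters in one period, of
\[ \sum_{j=1}^{m-1}(\tau_j+\tau'_j-\tau_0-\tau_m)(\delta_{j+1}-\delta_j). \]
By \eqref{convex}, this is $\ge0$ on the first side and $\le0$ on the second. So $\Psi=\max(\Psi^+,\Psi^-)$ near $y_0$, and $\Psi$ extends subharmonically across $\Gamma$.

\smallskip
\emph{Step 4: conclusion.}
The function $\Psi$ is subharmonic on $\CC\setminus\mathcal{E}$ and locally bounded on $\CC$. A closed countable set is polar, so $\Psi$ extends to a subharmonic function on $\CC$ \cite[Thm.~3.6.1]{Ra}. By Step 2 and the maximum principle, $\Psi\le0$. Hence $\tau_t(y)=0$ for all regular $y$ and all $t$.

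The projectors on the lines $\CC h_S$ therefore preserve $\cH^\circ$. This holds for every non-archimedean absolute value on $\CC$. A complex number that is bounded by $1$ for all of them is an algebraic integer. So the projectors preserve $\bar\ZZ\otimes_R\cH$. Their images there are finitely generated projective $\bar\ZZ$-modules of rank one, and these are free because $\bar\ZZ$ is a B\'ezout domain.
\end{proof}

\section{Proof of Proposition~\ref{core}}\label{s:limit}

We now let $y$ tend to $0$. By the analyticity noted before \eqref{finite}, all but finitely many rays from $0$ consist of regular points near $0$. Replacing $x$ by $e^{\ii\alpha}x$, we may assume that all small $y>0$ are regular.

Choose exponents $S_1,\dots,S_{|W|}$ on this segment, one in each orbit. Then $S_j=n_j\log y+O(1)$, where the $n_j$ are the eigenvalues of $C$ with their multiplicities. The function $\delta_{S_j}(y)$ has a limit $\delta_j$ as $y\to0$. By Lemma~\ref{grading}(b) and Proposition~\ref{integral}, we may take $h_j=h_{S_j}$ independent of $y$ and forming a basis of $\bar\ZZ\otimes_R\cH$ over $\bar\ZZ[v,v^{-1}]$. After enlarging $k$, the $h_j$ form an $A$-basis of $\cH$.

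\subsection{The ideals}

\begin{lem}\label{ideals}
The ideal $\cI_n$ is spanned by the $h_j$ with $n_j\ge n$.
\end{lem}

\begin{proof}
Let $\iota$ be the operator on $\CC W$ that equals $1$ on the eigenspaces of $C$ with eigenvalue $\ge n$ and $-1$ on the others. Put $q(f)=(\iota f,f)$.

Let $h\in\cI_n$, let $\kappa>0$ be irrational, and put $f=\bY(\kappa,y)h$. By \eqref{frob}, $f=O(y^{\kappa n})$ as $y\to0$. So $y^{-\kappa(2n-1)}q(f)\to0$. By \eqref{yode}, the derivative of this function with respect to $\log y$ is
\[ 2\kappa y^{-\kappa(2n-1)}\re\big(\iota(C-n+\tfrac12+y\Lambda)f,f\big), \]
which is $\ge0$ when $y\|\Lambda\|\le\frac12$. Hence $q(f)\ge0$ for such $y$.

Fix $y$ so small that, in addition, two conditions hold. First, $\re S_j>\re S_l$ whenever $n_j<n\le n_l$. Second, $q$ is negative definite on the span $E$ of the eigenvectors $u_{S_j}$ with $n_j<n$. The latter is possible because $E$ tends to the corresponding sum of eigenspaces of $C$.

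Write $h=\sum p_j(v)h_j$, and suppose that $p_j\ne0$ for some $j$ with $n_j<n$. Let $\kappa\to+\infty$ in an irrational coset of $\ZZ$ on which $p_j(v)\ne0$. By Lemma~\ref{grading}(a), the distance from $f/|f|$ to $E$ tends to $0$. So $q(f)<0$ for large $\kappa$, a contradiction.

Thus $\cI_n$ lies in the stated span. Both modules are saturated in $\cH$ and have the same rank, so they are equal.
\end{proof}

\subsection{The quotients}

Fix $n$. The $h_j$ with $n_j=n$ give a basis of $\cM_n$. For $\kappa\notin\Delta$, the map $\ell_\kappa$ induces an isomorphism $\ell^n_\kappa$ from the specialisation of $\cM_n$ to $\epsilon_n\CC W$. We view it as a matrix in this basis. Let $D$ be the diagonal matrix with entries $v^{\delta_j}$, for $n_j=n$.

\begin{lem}\label{layer}
\begin{itemize}
\item[(a)] For $\kappa\notin\Delta$, the map $\ell^n_\kappa$ carries the algebra of operators given by the left action of $\cH_\kappa$ onto the algebra of left multiplications on $\epsilon_n\CC W$.
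\item[(b)] The matrix $\ell^n_\kappa$ and its inverse extend holomorphically to $\re\kappa>0$.
\item[(c)] Let $\varepsilon>0$. For purely imaginary $\kappa\to\infty$, the matrix $\ell^n_\kappa$ is a scalar multiple of $\Theta D$, where $\|\Theta^{\pm1}\|=O(e^{\varepsilon|\kappa|})$.
\end{itemize}
\end{lem}

\begin{proof}
(a) First let $\kappa\neq0$ be purely imaginary, so that $z^{\kappa C}$ is unitary for $z>0$. Let $f=h\psi$. The function $p\mapsto z^{-\kappa C}f(zp)$ satisfies \eqref{sys} with $d\Lambda$ replaced by a term that is $O(z)$. Its value at $x$ tends to $\ell_\kappa h$ as $z\to0$. So it converges to the solution $f^0$ of the Knizhnik--Zamolodchikov system with $f^0(x)=\ell_\kappa h$.

The map $f\mapsto f^0$ commutes with $B_W$, because $C$ is central. On solutions of the latter system, $B_W$ commutes with right multiplication by $W$. Hence $\ell_\kappa\cH_\kappa\ell_\kappa^{-1}$ commutes with right multiplications. By analytic continuation this holds for all $\kappa\notin\Delta$. Comparing dimensions, $\ell_\kappa\cH_\kappa\ell_\kappa^{-1}$ is the algebra of all left multiplications.

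(b) Let $\eta$ be the projection $\cH\to\cH/\cI_{n+1}$, and let $h\in\cI_n$. By \eqref{frob}, as $z\to0$ through positive values,
\[ z^{-\kappa n}Y_\kappa(z)h\to\ell^n_\kappa h,\qquad z^{\kappa n}\eta\,Y_\kappa(z)^{-1}\to(\ell^n_\kappa)^{-1}\epsilon_n . \]
The convergence is locally uniform on $\{\re\kappa>0\}\setminus\Delta$. The left-hand sides are entire in $\kappa$ and $\Delta$ is discrete. By the maximum principle, the convergence extends across $\Delta$.

(c) For imaginary $\kappa$, the operator $\kappa\ad C$ is skew-Hermitian for the Hilbert--Schmidt norm. The recursion for the $F_j$, and the similar one for $F_\kappa^{-1}$, then give $\|F_\kappa(z)^{\pm1}\|=O(e^{\|\Lambda\||z|})$ uniformly in $\kappa$. Take $y>0$ small in terms of $\varepsilon$. By Lemma~\ref{grading}(a), in the basis $(h_j)$ of $\cH$,
\[ (\kappa y)^{\kappa C}\ell_\kappa=F_\kappa(\kappa y)^{-1}\bY(\kappa,y)=\Theta_0\diag(v^{\delta_j}),\qquad \|\Theta_0^{\pm1}\|=O(e^{\varepsilon|\kappa|}). \]
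By Lemma~\ref{ideals}, this matrix is block triangular, and its diagonal block of index $n$ is $(\kappa y)^{\kappa n}\ell^n_\kappa$. The corresponding block $\Theta$ of $\Theta_0$, and its inverse, obey the same bound.
\end{proof}

\subsection{End of the proof}

Let $\mathcal{N}$ be the algebra of endomorphisms of $\CC\otimes_R\cM_n$ over $\CC[v,v^{-1}]$. We grade it by $\RR$, giving $h_j$ the degree $\delta_j$ and $v$ the degree $1$. An element $u$ is homogeneous of degree $d$ exactly when $DuD^{-1}$ is $v^d$ times a constant matrix.

The algebra $\mathcal{D}=e_n\CC(v)\cH$ is a semisimple subalgebra of $\CC(v)\mathcal{N}$, so the trace form is non-degenerate on it. Let $\mathsf{P}$ be the projector of $\CC(v)\mathcal{N}$ on $\mathcal{D}$ that is orthogonal for the trace form. Let $\Av$ denote the average, on $\End(\epsilon_n\CC W)$, of the conjugations by right multiplications by elements of $W$. It is the orthogonal projector on the left multiplications. By Lemma~\ref{layer}(a), for all but finitely many $v$ we have
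\[ \mathsf{P}(u)=(\ell^n_\kappa)^{-1}\Av\big(\ell^n_\kappa u(\ell^n_\kappa)^{-1}\big)\ell^n_\kappa .\]
Every $v\in\CC^\times$ comes from some $\kappa$ with $\re\kappa>0$. So, by Lemma~\ref{layer}(b), $\mathsf{P}$ has no pole in $\CC^\times$, and it preserves $\mathcal{N}$.

Let $u$ be homogeneous of degree $d$. By Lemma~\ref{layer}(c), for every $\varepsilon>0$,
\[ D\,\mathsf{P}(u)D^{-1}=\Theta^{-1}\Av(\Theta DuD^{-1}\Theta^{-1})\Theta=O(v^de^{4\varepsilon|\kappa|}), \]
both as $v\to0$ and as $v\to\infty$. The entries on the left are finite sums of real powers of $v$. So only $v^d$ occurs, and $\mathsf{P}(u)$ is homogeneous of degree $d$. It follows that $\mathcal{D}$ is spanned by homogeneous elements of $\mathcal{N}$.

Choose a $\QQ$-linear map $\varrho:\RR\to\QQ$ with $\varrho(1)=1$. Adjoin a root of $v$ and replace each $h_j$ by $v^{-\varrho(\delta_j)}h_j$. An element of degree $d$ had entries $c_{jl}v^{d-\delta_j+\delta_l}$, where the exponent is an integer whenever $c_{jl}\ne0$. In the new basis its matrix is $v^{\varrho(d)}(c_{jl})$. So $\mathcal{D}$ is spanned by constant matrices.

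The reduced echelon basis of $\mathcal{D}$ therefore has entries in $\CC$. It also has entries in $k(v)$, since $\mathcal{D}$ is spanned by $e_nk(v)\cH$. So it has entries in $k$. Together with Lemma~\ref{ideals}, this proves Proposition~\ref{core}, and hence Theorem~\ref{main}.\qed

\section{Some consequences}

From now on $A$ is large enough for Theorem~\ref{main} to hold. We identify $kJ$ with $kW$. For $\chi\in\Irr(W)$, the character $\chi\circ\phi$ is the irreducible character of $k(v)\cH$ that specialises to $\chi$.

\subsection{Families}

For a maximal ideal $\fp$ of $R$, let $\cO_\fp$ be the localisation of $A$ at $\fp A$. It contains $\cO$.

\begin{cor}\label{families}
\begin{itemize}
\item[(a)] The families are the blocks of $J$. For each $\fp$, the algebras $\cO_\fp\cH$ and $R_\fp J$ have the same blocks and the same decomposition matrix.
\item[(b)] There is a homomorphism $\cH\to A[1/|W|]\,W$ that is the natural map at $v=1$ and becomes an isomorphism over $\cO[1/|W|]$.
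\end{itemize}
\end{cor}

\begin{proof}
The central idempotents of $k(v)W$ lie in $kW$. We have $\cO J\cap kW=J$ and $\cO_\fp J\cap kW=R_\fp J$. The residue field of $\cO_\fp$ is $(R/\fp)(v)$, and simple modules stay simple under a purely transcendental extension. So (a) follows from Theorem~\ref{main}(c). The order $R[1/|W|]\,W$ is maximal, so it equals $J[1/|W|]$. This gives (b).
\end{proof}

Part (b) extends Lusztig's isomorphism theorem, which was known for Coxeter groups (see \cite{Ge2}).

\begin{exmp}
Let $W=G_4$, with the parameters of \cite{MR}. The quotient of $\cH$ by the relation $\sigma^2+\sigma+1=0$ is $A\otimes J'$, where $J'$ is the Iwahori--Hecke algebra of type $A_2$ over $R$ with eigenvalues $\zeta_3$ and $\zeta_3^2$. Its characters form the family $(\phi_{1,4},\phi_{1,8},\phi_{2,5})$ of \cite[\S3.3]{MR}. The corresponding block of $J$ contains $J'$ and becomes isomorphic to it over $\cO$. The two orders have the same discriminant, so this block is $J'$.
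\end{exmp}

\begin{rem}
Let $W$ be a Weyl group with equal parameters. The function $a+A$ is strictly monotone on two-sided cells, so $\cM_n$ is a sum of two-sided cell modules. By \cite[Ch.~18]{Lu2}, such a module is the regular module for the corresponding factor of Lusztig's ring over $A$, with $\cH$ acting through Lusztig's homomorphism. Hence $J$ is Lusztig's ring tensored with $R$.
\end{rem}

\subsection{The symmetrising form}\label{ss:sym}

By \cite{CCPP}, the algebra $\cH$ has a symmetrising form $t$. Write $t=\sum_\chi\chi/c_\chi$, with Schur elements $c_\chi\in A$ \cite[Prop.~7.3.9]{GP}. The function $1/c_\chi$ is the value of $t$ on the inverse image under $\phi$ of a primitive idempotent of $kW$. Now $\phi$ is invertible at every $v\in\CC^\times$ that is not a root of unity, since the $e_n$ are defined there. So the zeros of $c_\chi$ in $\CC^\times$ are roots of unity, and
\[ c_\chi=f_\chi v^{-a(\chi)}\Phi_\chi(v), \]
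where $f_\chi\in R$ and $\Phi_\chi\in R[v]$ is a product of factors $1-\zeta v$ with $\zeta$ a root of unity. We put $A(\chi)=-\deg c_\chi$. Up to normalisation, $f_\chi$, $a(\chi)$ and $A(\chi)$ are the invariants of \cite{MR}.

\begin{thm}\label{sym}
\begin{itemize}
\item[(a)] The functions $a$ and $A$ are constant on families.
\item[(b)] The form $\sum_\chi\chi/f_\chi$ is a symmetrising form on the $R$-algebra $J$.
\end{itemize}
\end{thm}

Part (a) was known case by case; see \cite{BK}, \cite[Thm.~5.1]{MR} and \cite{Ch2}.

\begin{proof}
Fix $\fp$. Let $v'$ be a second variable, and let $\cO'$ be the localisation of $R[v,v']$ at the prime generated by $\fp$. By Theorem~\ref{main}(c), both $\sum\chi/c_\chi(v)$ and $\sum\chi/c_\chi(v')$ are symmetrising forms on $\cO'\otimes J$. They differ by a central unit, which acts on $\chi$ by
\[ (v/v')^{a(\chi)}\,\Phi_\chi(v')/\Phi_\chi(v). \]
The reduction of this scalar modulo $\fp$ depends only on the block of $R_\fp J$ containing $\chi$. The extreme coefficients of $\Phi_\chi$ are units. So the valuation and the degree in $v$ of the reduction are $a(\chi)$ and $A(\chi)$. Letting $\fp$ vary gives (a).

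By (a), there is a central unit of $\cO J$ that acts on each $\chi$ by $v^{-a(\chi)}$. Hence $t'=\sum\chi/(f_\chi\Phi_\chi)$ is a symmetrising form on $\cO J$. Its values on $J$ lie in $\cO\cap k[[v]]\subset R[[v]]$, and its constant term is $\sum\chi/f_\chi$. Its Gram determinant in a basis of $R_\fp J$ is a unit of $R_\fp((v))$. The constant term of this determinant is non-zero, because $\sum\chi/f_\chi$ is non-degenerate over $k$. The lowest coefficient of a unit of $R_\fp((v))$ is a unit, so (b) follows.
\end{proof}

Following \cite{MR}, we call $\fp$ \emph{bad} if it contains some $f_\chi$. Let $R'$ be obtained from $R$ by inverting the $f_\chi$. For each $\chi$, choose a $J$-lattice $L_\chi$ that affords it.

\begin{cor}\label{cellular}
After enlarging $k$, the algebra $R'\otimes_R\cH$ is standardly based in the sense of \cite{DR}. More precisely, it has a basis $(C^\chi_{s,s'})$ over $R'[v,v^{-1}]$, with $\chi\in\Irr(W)$ and $1\le s,s'\le\chi(1)$, such that the elements with $n_\chi\ge n$ span $R'\cI_n$ and
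\[ hC^\chi_{s,s'}\equiv\sum_ur^\chi_h(u,s)\,C^\chi_{u,s'},\qquad C^\chi_{s,s'}h\equiv\sum_u\tilde r^\chi_h(s',u)\,C^\chi_{s,u} \pmod{R'\cI_{n_\chi+1}} \]
for all $h\in\cH$, where $r^\chi_h$ is independent of $s'$ and $\tilde r^\chi_h$ is independent of $s$.
\end{cor}

\begin{proof}
By Theorem~\ref{sym}(b) and the Schur relations \cite[\S7.2]{GP}, we have $R'J=\prod_\chi\End_{R'}(R'L_\chi)$. Hence $R'M_n=\bigoplus_{n_\chi=n}R'L_\chi\otimes L'_\chi$, with $L'_\chi$ projective of rank $\chi(1)$ over $R'$. After enlarging $k$, all these modules are free. The left action of $\cH$ on $\cM_n$ is through $\phi$, so it is on the first factors. The right action commutes with $J_n$, so it is on the second factors. Lift tensor product bases from $R'\cM_n$ to $R'\cI_n$.
\end{proof}

\subsection{Decomposition matrices}

Let $\theta:A\to F$ be any homomorphism to a field. It defines algebras $F\cH$ and $FJ$, and the second depends only on the restriction of $\theta$ to $R$. An $FJ$-module $E$ gives an $F\cH$-module $\phi^*E$. If $E$ is simple, let $n(E)$ be the index $n$ with $J_nE\ne0$.

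\begin{thm}\label{dec}
There is an injection $L\mapsto E_L$ from the set of simple $F\cH$-modules to the set of simple $FJ$-modules such that $[\phi^*E_L:L]=1$ and
\[ [\phi^*E:L]\ne0\ \Longrightarrow\ E\cong E_L\ \text{ or }\ n(E)>n(E_L) \]
for all simple $E$. The decomposition matrix of $\cH$ at $\theta$ is the product of the decomposition matrix $([FL_\chi:E])$ of $J$ and the matrix $([\phi^*E:L])$.

In particular, if $\theta(f_\chi)\ne0$ for all $\chi$, then $F\cH$ has a basic set of ordinary characters on which the decomposition matrix is unitriangular for the order given by $a+A$.
\end{thm}

\begin{proof}
We adapt Lusztig's argument \cite[Ch.~18]{Lu2}. By Theorem~\ref{main}(b), the $F\cI_n$ are ideals of $F\cH$ with successive quotients $F\cM_n$. For a simple $F\cH$-module $L$, let $n(L)$ be the largest $n$ with $\cI_nL\ne0$.

Let $E$ be a simple $FJ_n$-module. It is killed by $\cI_{n+1}$. Since $\cM_n$ is a left ideal of $\cJ_n$, the space $F\cM_ne$ is a $J_n$-submodule for each $e\in E$, so it is $0$ or $E$. The vectors for which it is $0$ form an $F\cH$-submodule $E^0$, killed by $\cI_n$. Every other vector generates $E$. So $L_E=E/E^0$ is either zero or simple with $n(L_E)=n$. All other composition factors $L$ of $\phi^*E$ have $n(L)<n$.

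Conversely, let $L$ be simple with $n(L)=n$. The space $T=F\cM_n\otimes_{F\cH}L$ is an $FJ_n$-module, and multiplication maps it onto $L$. The kernel is killed by $\cI_n$, because $b\sum b_j\otimes l_j=b\otimes\sum b_jl_j$ for $b\in\cI_n$. So exactly one composition factor $E$ of the $FJ_n$-module $T$ has $L_E\ne0$, and then $L_E\cong L$.

If also $L_{E'}\cong L$, multiplication gives a $J_n$-linear surjection $T\cong F\cM_n\otimes_{F\cH}L_{E'}\to E'$. So $E'\cong E$. Setting $E_L=E$ proves the first assertion.

The second holds because $\phi^*(A\otimes L_\chi)$ is an $\cH$-lattice affording $\chi$. If no $\theta(f_\chi)$ vanishes, the $FL_\chi$ are precisely the simple $FJ$-modules, by the proof of Corollary~\ref{cellular}. This gives the last assertion.
\end{proof}

For $F=\CC$ the last assertion is contained in \cite[\S3]{CGG}. For Weyl groups see \cite{GR}, and for $G(d,1,n)$ see \cite{Bo}. When $F$ has bad characteristic and is large enough, Corollary~\ref{families}(a) identifies the first factor in Theorem~\ref{dec} with the decomposition matrix of $\cO_\fp\cH$. The matrices tabulated in \cite{MR} are thus factors of the decomposition matrices of all specialisations of $\cH$ in that characteristic.

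\begin{thebibliography}{GGOR}

\bibitem[BC]{BC} Y. Berest and O. Chalykh, Quasi-invariants of complex reflection groups, \emph{Compos. Math.} 147 (2011), 965--1002.

\bibitem[Bi]{Bi} G. D. Birkhoff, General theory of linear difference equations, \emph{Trans. Amer. Math. Soc.} 12 (1911), 243--284.

\bibitem[BR]{BR} C. Bonnaf\'e and R. Rouquier, Cherednik algebras and Calogero--Moser cells, arXiv:1708.09764.

\bibitem[Bo]{Bo} C. Bowman, The many integral graded cellular bases of Hecke algebras of complex reflection groups, arXiv:1702.06579.

\bibitem[BK]{BK} M. Brou\'e and S. Kim, Familles de caract\`eres des alg\`ebres de Hecke cyclotomiques, \emph{Adv. Math.} 172 (2002), 53--136.

\bibitem[BMR]{BMR} M. Brou\'e, G. Malle and R. Rouquier, Complex reflection groups, braid groups, Hecke algebras, \emph{J. reine angew. Math.} 500 (1998), 127--190.

\bibitem[BM]{BM} M. Brou\'e and J. Michel, Sur certains \'el\'ements r\'eguliers des groupes de Weyl et les vari\'et\'es de Deligne--Lusztig associ\'ees, in \emph{Finite reductive groups}, Progr. Math. 141, Birkh\"auser, 1997, 73--139.

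\bibitem[CCPP]{CCPP} E. Chavli, M. Chlouveraki, G. Pfeiffer and K. Psaromiligkos, The BMM symmetrising trace conjecture holds for all complex reflection groups, arXiv:2611.21912.

\bibitem[Ch1]{Ch1} M. Chlouveraki, \emph{Blocks and families for cyclotomic Hecke algebras}, Lecture Notes in Math. 1981, Springer, 2009.

\bibitem[Ch2]{Ch2} M. Chlouveraki, Degree and valuation of the Schur elements of cyclotomic Hecke algebras, \emph{J. Algebra} 320 (2008), 3935--3949.

\bibitem[CGG]{CGG} M. Chlouveraki, I. Gordon and S. Griffeth, Cell modules and canonical basic sets for Hecke algebras from Cherednik algebras, arXiv:1104.4070.

\bibitem[DR]{DR} J. Du and H. Rui, Based algebras and standard bases for quasi-hereditary algebras, \emph{Trans. Amer. Math. Soc.} 350 (1998), 3207--3235.

\bibitem[DO]{DO} C. F. Dunkl and E. M. Opdam, Dunkl operators for complex reflection groups, \emph{Proc. London Math. Soc.} 86 (2003), 70--108.

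\bibitem[EV]{EV} P. Etingof and A. Varchenko, Periodic and quasi-motivic pencils of flat connections, arXiv:2401.00636.

\bibitem[Ge1]{Ge1} M. Geck, Hecke algebras of finite type are cellular, \emph{Invent. Math.} 169 (2007), 501--517.

\bibitem[Ge2]{Ge2} M. Geck, On Iwahori--Hecke algebras with unequal parameters and Lusztig's isomorphism theorem, arXiv:0711.2522.

\bibitem[GP]{GP} M. Geck and G. Pfeiffer, \emph{Characters of finite Coxeter groups and Iwahori--Hecke algebras}, Oxford Univ. Press, 2000.

\bibitem[GR]{GR} M. Geck and R. Rouquier, Filtrations on projective modules for Iwahori--Hecke algebras, in \emph{Modular representation theory of finite groups}, de Gruyter, 2001, 211--221.

\bibitem[GGOR]{GGOR} V. Ginzburg, N. Guay, E. Opdam and R. Rouquier, On the category $\cO$ for rational Cherednik algebras, \emph{Invent. Math.} 154 (2003), 617--651.

\bibitem[Lu1]{Lu1} G. Lusztig, Cells in affine Weyl groups II, \emph{J. Algebra} 109 (1987), 536--548.

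\bibitem[Lu2]{Lu2} G. Lusztig, \emph{Hecke algebras with unequal parameters}, CRM Monograph Series 18, Amer. Math. Soc., 2003.

\bibitem[Ma]{Ma} G. Malle, On the rationality and fake degrees of characters of cyclotomic algebras, \emph{J. Math. Sci. Univ. Tokyo} 6 (1999), 647--677.

\bibitem[MR]{MR} G. Malle and R. Rouquier, Familles de caract\`eres de groupes de r\'eflexions complexes, \emph{Represent. Theory} 7 (2003), 610--640.

\bibitem[Op]{Op} E. M. Opdam, Dunkl operators, Bessel functions and the discriminant of a finite Coxeter group, \emph{Compositio Math.} 85 (1993), 333--373.

\bibitem[Ra]{Ra} T. Ransford, \emph{Potential theory in the complex plane}, Cambridge Univ. Press, 1995.

\bibitem[Ro]{Ro} R. Rouquier, Familles et blocs d'alg\`ebres de Hecke, \emph{C. R. Acad. Sci. Paris S\'er. I} 329 (1999), 1037--1042.

\bibitem[Xu]{Xu} X. Xu, Representations of quantum groups arising from the Stokes phenomenon, arXiv:2012.15673.

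\end{thebibliography}

\end{document}
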